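\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Finite-time blowup for the two-dimensional Navier--Stokes equation on a complete surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, complete Riemannian surface of finite area on which the unforced Navier--Stokes equation is locally wellposed for all data with finite energy and dissipation rate, but has solutions that blow up in finite time. Blowup occurs for an open set of data containing smooth, compactly supported vector fields. The $L^2$ norm of the strain and the $L^6$ norm of the velocity are both comparable to $(T_{max}-t)^{-1/4}$. Global regularity in two dimensions is known on compact surfaces and on certain noncompact surfaces of bounded geometry; our result shows that it does not extend to all complete surfaces. The proof shows that a general class of dyadic systems with three-dimensional scaling can be realized, up to small errors, by the Navier--Stokes equation on a chain of nearly round spheres.
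\end{abstract}

\tableofcontents

\section{Introduction}

The motion of a viscous incompressible fluid on a Riemannian surface $(M,g)$, with no external force, is governed by the Navier--Stokes equation
\begin{equation}\label{NS}
\partial_t u+\nabla_u u-2\nu\dv Du+\nabla p=0,\qquad \dv u=0.
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, $\nu>0$ is the viscosity, and $Du=\frac12(\nabla u+\nabla u^T)$ is the strain. This form of the viscous term, due to Ebin and Marsden \cite{EM}, is the one that comes from the Newtonian stress; see also \cite{CCD}. Strong solutions satisfy
\begin{equation}\label{energy}
\frac12\|u(t)\|_{L^2}^2+2\nu\int_0^t\|Du(\tau)\|_{L^2}^2\,d\tau=\frac12\|u^0\|_{L^2}^2.
\end{equation}

In the plane, strong solutions exist for all time by the theorems of Leray \cite{Leray} and Ladyzhenskaya \cite{Lady}. The same is true on compact surfaces \cite{BH,SW,SSW}. For noncompact surfaces, global wellposedness was proven by Chan and Czubak on the hyperbolic plane \cite{CC2}, and by Pierfelice on simply connected surfaces with pinched negative curvature and bounded geometry \cite{Pier}; see also \cite{WB}. These results leave open whether the geometric hypotheses are needed: are strong solutions global on every smooth, complete surface?

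We show that they are not. Our surface is a chain of small, nearly round spheres, with consecutive spheres coupled through a long, thin torus that acts as a drive belt. A round sphere has rigid rotations, which dissipate no energy. If the sphere is deformed by an amount $s$, these motions are damped at a rate of order $s^2$, while the nonlinearity couples them at a rate of order $s$. Letting $s\to0$ along the chain strengthens the nonlinearity relative to the viscosity, enough to give the rotations the scaling of a three-dimensional fluid. We then choose the shapes of the spheres so that each one sets off the next.

\subsection{Definition of strong solutions and dyadic systems}

Let $V$ be the space of divergence free vector fields $u\in L^2(M)$ with $Du\in L^2(M)$. This is the space of divergence free $H^1$ fields when $H^1$ is defined through the strain, as in \cite{CC2}. Let $H$ be the closure of $V$ in $L^2$, and let
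\begin{equation}
\fa(u,\phi)=2\int_M Du:D\phi,\qquad \fb(u,\phi)=2\int_M Du:(u\otimes\phi),\qquad \|u\|_V^2=\fa(u,u).
\end{equation}
Since $\nabla_uu=2(Du)u-\frac12\nabla|u|^2$, we have $\fb(u,\phi)=\int\nabla_uu\cdot\phi$ for all $\phi$ in $C^\infty_{c,\sigma}$, the space of smooth, compactly supported, divergence free fields.

\begin{definition}
A strong solution of \eqref{NS} is a function $u\in C([0,T);V)$ such that for all $\phi\in C^\infty_{c,\sigma}$,
\begin{equation}
\frac{d}{dt}\langle u,\phi\rangle+\nu\,\fa(u,\phi)+\fb(u,\phi)=0.
\end{equation}
\end{definition}

Fix $\lambda>1$. For a real sequence $x=(x_j)_{j\ge0}$, let
\begin{equation}
\|x\|_{\cH^1}^2=\sum_{j\geq 0}\lambda^{2j}x_j^2,\qquad |x|_\infty=\sup_{j\geq 0}\lambda^j|x_j|,\qquad \hat x_k=(x_{k-1},x_k).
\end{equation}

\begin{definition}
For $k\ge1$, let $Q_k$ be a positive definite symmetric bilinear form and $l_k$ a linear form on $\R^2$, and suppose that the pairs $(Q_k,l_k)$ take finitely many values. Let
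\begin{align}
\fa_0(x,y)&=\sum_{k\ge1}\lambda^{2k}Q_k(\hat x_k,\hat y_k),\\
\fb_0(x,y)&=\sum_{k\ge1}\lambda^{5k/2}\,l_k(\hat x_k)\,(x_ky_{k-1}-x_{k-1}y_k).
\end{align}
Writing $A_0x=\fa_0(x,\cdot)$ and $B_0(x)=\fb_0(x,\cdot)$, we call
$\partial_tx+A_0x+B_0(x)=0$
an admissible dyadic system.
\end{definition}

\subsection{Statement of the main results}

\begin{theorem}\label{Main}
There is a smooth, complete, connected, oriented Riemannian surface $M$, without boundary and of finite area, such that the following hold for all $\nu>0$.
\begin{enumerate}
\item The space $C^\infty_{c,\sigma}$ is dense in $V$, and $\|u\|_{L^6}\le C\|u\|_V$ for all $u\in V$. For all $u^0\in V$ there is a unique maximal strong solution $u\in C([0,T_{max});V)$. It is smooth on $M\times(0,T_{max})$ and satisfies \eqref{energy}.
\item There is an open set $\mathcal U\subset V$, containing an element of $C^\infty_{c,\sigma}$, such that $T_{max}<+\infty$ for all $u^0\in\mathcal U$. For these solutions and all $0\le t<T_{max}$,
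\begin{equation}
\frac{c}{(T_{max}-t)^{1/4}}\le\|u(t)\|_{L^6}\le C\|Du(t)\|_{L^2}\le\frac{C'}{(T_{max}-t)^{1/4}},
\end{equation}
where $c,C,C'>0$ depend only on $M$ and $\nu$.
\end{enumerate}
\end{theorem}

The proof has two independent parts. The first realizes any admissible dyadic system on a surface, with errors that are small uniformly over all scales.

\begin{theorem}\label{Real}
For each admissible dyadic system there is a constant $C_0$ with the following property. For all $\eta>0$, there are a surface $M$ as in Theorem \ref{Main} satisfying part 1 of that theorem, a number $\gamma>0$, and fields $e_j\in C^\infty_{c,\sigma}$, such that the maps
\[
Jx=\sum_{j\geq 0}x_je_j,\qquad Pu=\big(\langle u,e_j\rangle\big)_{j\ge0}
\]
have norm at most $C_0$ between $\ell^2$ and $H$ and between $\cH^1$ and $V$. Furthermore, for all $x\in\cH^1$ and $u,\phi\in V$,
\begin{align}
\|PJx-x\|_{\cH^1}&\le\eta\|x\|_{\cH^1},\label{R1}\\
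|\fa(Jx,\phi)-\fa_0(x,P\phi)|&\le\eta\|x\|_{\cH^1}\|\phi\|_V,\label{R2}\\
|\gamma\fb(u,\phi)-\fb_0(Pu,P\phi)|&\le\eta\|u\|_V^2\|\phi\|_{L^2}^{1/2}\|\phi\|_V^{1/2},\label{R3}\\
|Pu|_\infty&\le C_0\|u\|_{L^6}.\label{R4}
\end{align}
\end{theorem}

The second part gives a dyadic system whose blowup survives such errors.

\begin{theorem}\label{Dyadic}
There are an admissible dyadic system, a finitely supported sequence $x^0$, and constants $\eta_0,C_1>0$ with the following property. Suppose that $x\in C([0,T);\cH^1)$ has $C^1$ components, that $x(0)=x^0$, and that, with $X(t)=|x(t)|_\infty$,
\begin{equation}\label{pert}
\partial_tx+A_0x+B_0(x)=G,\qquad |G_j(t)|\le\eta_0\lambda^{j/2}X(t)^2.
\end{equation}
Then $T\le C_1$, and for all $0\le t<T$,
\begin{equation}\label{Xbounds}
X(t)\ge1,\qquad \int_0^t(t-\tau)^{-3/4}X(\tau)^2\,d\tau\le C_1X(t).
\end{equation}
If $X$ is unbounded, then $C_1^{-1}\le(T-t)^{1/4}X(t)\le C_1$ for all $0\le t<T$.
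\end{theorem}

\begin{remark}
The surface has infinite genus and unbounded curvature, and the cascade runs out along its single end as $t\to T_{max}$. Theorem \ref{Main} asserts the blowup of global norms. It does not assert that a singularity forms at a point of $M$.
\end{remark}

\subsection{Organization}

Section \ref{SecDisc} compares these results with earlier work. Section \ref{SecPrelim} collects some standard inequalities, and Section \ref{SecLWP} proves local wellposedness. We construct the surface in Section \ref{SecSurf} and prove Theorem \ref{Real} in Section \ref{SecDyn}. Theorems \ref{Dyadic} and \ref{Main} are proven in Section \ref{SecBlow}. The computations on the round sphere are in Appendix \ref{App}.

\section{Discussion}\label{SecDisc}

\subsection{Where the classical argument fails}

For $u\in C^\infty_{c,\sigma}$ we have
\[
2\int|Du|^2=\int|\nabla u|^2-\int K_g|u|^2,
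\]
where $K_g$ is the Gauss curvature. The dissipation therefore controls the full gradient, up to the energy, when the curvature is bounded above. On a small, nearly round sphere, the two terms on the right can almost cancel. As a result, the inequality $\|u\|_{L^4}^2\le C\|u\|_{L^2}\|u\|_V$, on which the two-dimensional theory rests, fails on our surface. What remains is the embedding $V\hookrightarrow L^6$, as in three dimensions. The rate in Theorem \ref{Main} is Leray's three-dimensional rate, and Proposition \ref{LWP} shows that no solution on $M$ blows up more slowly in $V$.

\subsection{Relationship to previous literature}

Chan and Czubak \cite{CC1} found nonunique finite energy solutions on the hyperbolic plane; see also Khesin and Misio{\l}ek \cite{KM}. These solutions are gradients of harmonic functions, and they are possible because $C^\infty_{c,\sigma}$ is not dense in $V$ there. Global wellposedness holds once the problem is suitably formulated \cite{CC2,Pier}. On our surface $C^\infty_{c,\sigma}$ is dense in $V$, and the blowup is caused by a nonlinear transfer of energy.

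Miller \cite{Miller} found divergence free fields on the three-dimensional torus on whose span the projection of the exact nonlinearity is a nearest neighbor dyadic nonlinearity, and deduced blowup for the equation constrained to these modes. We also evaluate the exact nonlinearity on a family of modes with nearest neighbor interactions. Here no constraint is imposed on the equation, because the viscosity keeps the solution close to their span. Tao \cite{TaoU} embedded finite-dimensional quadratic systems in the Euler equation on manifolds of high dimension. Designing a manifold whose low spectrum models a prescribed graph goes back to Colin de Verdi\`ere \cite{CdV}. The interaction on one of our spheres is that of the Suslov top, a rigid body with one component of its angular velocity held at zero \cite{Suslov}.

Blowup for a dyadic system with three-dimensional scaling was first proven by Tao \cite{Tao}, and we use his idea of delaying an instability by giving it an exponentially small seed. Our amplifier is the nonlinearity of the Obukhov model. Palasek \cite{Pal} proved blowup for a forced version of that model. Cheskidov, Dai, and Palasek \cite{CDP} have announced unforced blowup when a small quadratic seed term is added. Theorem \ref{Dyadic} also requires an upper bound on the amplitude at each stage. We obtain it by driving each stage linearly with the preceding pulse, whose time integral does not depend on its height. This is the principle behind the area theorem of McCall and Hahn \cite{MH}.

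\section{Definitions and preliminaries}\label{SecPrelim}

We use Korn's inequality in the following form. If $U$ is a connected, relatively compact Lipschitz domain in a surface, and $U'\subset U$ is open and nonempty, then
\begin{equation}\label{Korn}
\|w\|_{L^6(U)}+\|\nabla w\|_{L^2(U)}\le C\big(\|Dw\|_{L^2(U)}+\|w\|_{L^2(U')}\big).
\end{equation}
By compactness, the last term may be replaced by any continuous seminorm on $H^1(U)$ that is a norm on the Killing fields. The constant in \eqref{Korn} is uniform over planar domains of bounded diameter that are star-shaped with respect to a disc $U'$ of fixed radius \cite{KO}.

When we multiply all lengths by $L$, we rescale vector fields so as to preserve their pointwise length. Then $\|Du\|_{L^2}$ is unchanged, $\|u\|_{L^p}$ is multiplied by $L^{2/p}$, and $\fb$ is multiplied by $L$. A stream function for $u$ is a function $\psi$ with $d\psi=\iota_u\,dA$.

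For a linear functional $f$ on $V$, let
\[
\|f\|_*=\sup_{\phi\neq 0}\frac{|\langle f,\phi\rangle|}{\|\phi\|_{L^2}^{1/2}\|\phi\|_V^{1/2}}.
\]
We use the same notation for functionals on $\cH^1$, with $\ell^2$ and $\cH^1$ in place of $L^2$ and $V$.

\begin{proposition}\label{B0}
For an admissible dyadic system,
\[
|B_0(x)_j-B_0(y)_j|\le C\lambda^{j/2}|x-y|_\infty\big(|x|_\infty+|y|_\infty\big),\qquad \|B_0(x)\|_*\le C|x|_\infty^2.
\]
\end{proposition}

\begin{proof}
The component $B_0(x)_j$ is $\lambda^{5j/2}$ times a bounded quadratic form in $x_{j-1},x_j,x_{j+1}$, which gives the first bound. The second follows because $|\phi_j|\le\min(\|\phi\|_{\ell^2},\lambda^{-j}\|\phi\|_{\cH^1})$ implies
$\sum\lambda^{j/2}|\phi_j|\le C\|\phi\|_{\ell^2}^{1/2}\|\phi\|_{\cH^1}^{1/2}$.
\end{proof}

If $u$ solves \eqref{NS} with viscosity $1$, then $\nu u(\nu t)$ solves it with viscosity $\nu$. We take $\nu=1$ from now on.

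\section{Local wellposedness}\label{SecLWP}

\begin{proposition}\label{LWP}
Suppose that $M$ has finite area, that $\|u\|_{L^6}\le C\|u\|_V$ on $V$, and that $C^\infty_{c,\sigma}$ is dense in $V$. Then part 1 of Theorem \ref{Main} holds. If $T_{max}<+\infty$, then $\|u(t)\|_V\ge c(T_{max}-t)^{-1/4}$.
\end{proposition}

\begin{proof}
We use the method of Fujita and Kato \cite{FK}. The form $\fa$ is closed and coercive. Let $A$ be the associated self-adjoint operator on $H$, and let $B(u)=\fb(u,\cdot)$. By H\"older's inequality,
\[
\left|\int Du:(v\otimes\phi)\right|\le\|Du\|_{L^2}\|v\|_{L^6}\|\phi\|_{L^2}^{1/2}\|\phi\|_{L^6}^{1/2},
\]
so $B$ is a bounded quadratic map from $V$ to the functionals with finite $\|\cdot\|_*$ norm. Testing $f$ against $A^{1/2}e^{-tA}\phi$ for $\phi\in H$ gives
\begin{equation}\label{smooth}
\|e^{-tA}f\|_V\le Ct^{-3/4}\|f\|_*,
\end{equation}
with an absolute constant. By density, strong solutions are exactly the solutions in $C([0,T);V)$ of
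\[
u(t)=e^{-tA}u^0-\int_0^te^{-(t-\tau)A}B(u(\tau))\,d\tau.
\]
The contraction mapping theorem gives a unique solution for a time at least $c\|u^0\|_V^{-4}$, and hence the lower bound at blowup. Density also gives $\fb(u,u)=0$, and \eqref{energy} follows because $\partial_tu\in C([0,T);V')$.

For $\alpha$ near $1$, the function $u(\alpha t)$ solves the same fixed point problem with $A,B$ replaced by $\alpha A,\alpha B$. The fixed point depends smoothly on $\alpha$, so $u\in C^\infty((0,T_{max});V)$. De Rham's theorem provides a pressure. Interior regularity for the stationary Stokes system, applied to $u$ and its time derivatives, then gives smoothness in space.
\end{proof}

\section{Construction of the surface}\label{SecSurf}

Fix an admissible dyadic system. In this section and the next, implicit constants depend only on this system, and $s_0>0$ is sufficiently small. For $j\ge0$, let
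\begin{equation}
s_j=s_0\lambda^{-j/2},\qquad L_j=s_j\lambda^{-j}=s_j^3/s_0^2,\qquad d_j=s_j^{20},\qquad \rho_j=\exp(-s_j^{-4}).
\end{equation}
Sphere $k\ge1$ will have radius $L_k$ and deformation $s_k$. Belt $j\ge0$ will have width of order $d_j$, and will join spheres $j$ and $j+1$. Belt $0$ is attached only to sphere $1$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,4]$ and to $0$ on $[8,\infty)$.

\subsection{The belts}

Fix a smooth, nonconstant function $h\ge1$ on $\R/20\Z$ with $h=1$ on $[-5,5]$. Let $Z=\R\times(\R/20\Z)$, with coordinate $\zeta=\zeta_1+i\zeta_2$ and metric $h(\zeta_2)^2d\zeta_1^2+d\zeta_2^2$. The field $K=\partial_{\zeta_1}$ is Killing, and has nonzero flux through the cross sections $\{\zeta_1=\text{const}\}$. We call a set $I\times(\R/20\Z)$, where $I$ is an interval of length $4$, a plain piece.

Every Killing field on a plain piece is a multiple of $K$. Indeed, it preserves the nonconstant curvature $-h''/h$, so it has the form $fK$ on an open set. The equation $D(fK)=0$ forces $\nabla f=0$, and a Killing field on a connected surface is determined by its restriction to an open set.

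Next we define a junction. Take the Euclidean disc $\{|\zeta|<4\}$ and the part $\{|\zeta_1|<10\}$ of $Z$. Cut both along the real segment $[-1,1]$, and glue the upper lip of each cut to the lower lip of the other. The resulting oriented surface has two cone points of angle $4\pi$. Away from them its metric is smooth, and $\partial_{\zeta_1}$, taken on both sheets, is a Killing field, which we again call $K$.

Let $r$ be the distance to the nearer cone point. In the coordinate $z$ with $z^2=\zeta\mp1$, the metric near a cone point is $4|z|^2|dz|^2$. For small $\rho>0$, replace it by
\[
4\big(|z|^2+\rho\,\chi(16|z|^2/\rho)\big)|dz|^2.
\]
This changes the metric only where $r<\rho/2$, and gives a smooth surface $Y_\rho$.

\begin{lemma}\label{Junction}
There is a smooth, divergence free field $K_\rho$ on $Y_\rho$, equal to $K$ where $r\ge\frac12$, with $|K_\rho|\lesssim1$ and $\|DK_\rho\|_{L^2}\lesssim|\log\rho|^{-1/2}$. Furthermore, uniformly in $\rho$,
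\begin{equation}\label{JKorn}
\|w\|_{L^6(Y_\rho)}\lesssim\|Dw\|_{L^2(Y_\rho)}
\end{equation}
for every $H^1$ field $w$ with zero flux through $\{\zeta_1=8\}$. The same inequality holds on a plain piece, for fields with zero flux through its middle cross section.
\end{lemma}

\begin{proof}
Near the cone points, $K$ has the stream function $\zeta_2$, and $|\zeta_2|\le r$. Replace it by $\zeta_2\,\chi(12\log r/\log\rho)$. The new function vanishes for $r\le\rho^{2/3}$ and is unchanged for $r\ge\rho^{1/3}$. In between, its gradient is bounded and its Hessian is $O(r^{-1}|\log\rho|^{-1})$. This gives $K_\rho$.

On a plain piece, and on the fixed domain $Y_\rho\cap\{r>\frac14\}$, the absolute value of the flux is a norm on the Killing fields. The inequality on these domains therefore follows from Korn's inequality. Cover $\{\rho<r<\frac12\}$ by a fixed number of annular sectors of opening $\pi/4$. Each is star-shaped with respect to a disc of fixed radius lying in $\{r>\frac14\}$, so \eqref{Korn} extends the bound to $\{r>\rho\}$. Finally, the caps $\{r<2\rho\}$ are rescalings of one fixed surface, so \eqref{Korn} gives
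\[
\|w\|_{L^6(r<2\rho)}\lesssim\rho^{1/3}\|Dw\|_{L^2(r<2\rho)}+\|w\|_{L^6(\rho<r<2\rho)}.\qedhere
\]
\end{proof}

To form the belt $\mathcal B_j$, close $Z$ into a torus by identifying $\zeta_1$ with $\zeta_1+1/d_j$. Attach discs as above, with $\rho=\rho_j$, at $\zeta=0$ and at $\zeta=1/(2d_j)$. We call these the first and second discs, and we omit the first when $j=0$. Then multiply all lengths by $d_j$.

\subsection{The spheres}

Let $(S^2,g_0)$ be the unit sphere, with points $\xi\in\R^3$. For a symmetric matrix $N$ and $\omega\in\R^3$, let
\begin{equation}\label{sphdefs}
\sigma=\xi\cdot N\xi,\qquad R_\omega=\omega\times\xi,\qquad \tau_\omega=R_\omega\cdot\nabla\sigma.
\end{equation}
On $S^2$, the operators $\nabla$, $\Delta$, $\dv_0$, and $D_0$ refer to $g_0$, and $Su$ is the trace-free part of $D_0u$. For a conformal metric $mg_0$, viewing strains as endomorphisms, we have
\begin{equation}\label{conf}
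Du=D_0u+\frac{u\cdot\nabla m}{2m}I.
\end{equation}
A field is divergence free for $mg_0$ exactly when $\dv_0(mu)=0$, and in that case $Du=Su$.

We now choose $N$ for sphere $k$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis, and identify $\R^2$ with the horizontal plane $\mathbf e_3^\perp$. Define $c_j>0$ by
\[
c_0^2=\frac{8\pi}3L_1^2,\qquad c_j^2=\frac{8\pi}3(L_j^2+L_{j+1}^2)\quad(j\ge1),
\]
and let $\Gamma_k=\diag(L_k/c_{k-1},L_k/c_k)$. The matrices $\Gamma_k$ take two values, which do not depend on $s_0$. By Proposition \ref{Comp}, there is a symmetric matrix $N_k^0$, with $N_k^0\mathbf e_3=0$, whose functions $\tau_\omega$ satisfy
\begin{equation}\label{choice1}
\frac23\int_{S^2}\tau_\omega\tau_{\omega'}=Q_k(\Gamma_k^{-1}\omega,\Gamma_k^{-1}\omega')\qquad\text{for all }\omega,\omega'\in\R^2.
\end{equation}
Choose $v_k\in\R^2$ so that
\begin{equation}\label{choice2}
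\frac{16\pi}{15}(\det\Gamma_k)\,v_k\cdot\Gamma_ky=l_k(y)\qquad\text{for all }y\in\R^2.
\end{equation}
On sphere $k$ we use \eqref{sphdefs} with
\[
N=N_k^0+\theta\,(v_k\otimes\mathbf e_3+\mathbf e_3\otimes v_k),\qquad\theta=s_0^{1/8}.
\]
For this matrix, \eqref{choice1} holds up to an error $O(\theta|\omega||\omega'|)$. In particular, $\|\tau_\omega\|_{L^2}\gtrsim|\omega|$ for $\omega\in\R^2$.

Write $s=s_k$ and $m_0=1+s\sigma$. Since $\Delta\tau_\omega=-6\tau_\omega$, the field
\begin{equation}
U_\omega=R_\omega+\frac{s}{6m_0}\nabla\tau_\omega
\end{equation}
is divergence free for $m_0g_0$. Its strain is $\frac s6S\nabla\tau_\omega+O(s^2|\omega|)$.

The belts will be attached at $p_1=\mathbf e_2$ and $p_2=\mathbf e_1$. For each $p$, the map $\omega\mapsto U_\omega(p)$ is an $O(s)$ perturbation of the surjection $\omega\mapsto\omega\times p$ onto $T_pS^2$. For $i=1,2$ we may therefore choose $\omega^i=\mathbf e_i+O(s)$ so that $U^i=U_{\omega^i}$ vanishes at $p_{3-i}$ and has unit length for $m_0g_0$ at $p_i$.

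Near $p_i$, choose a holomorphic coordinate $\zeta$ centered at $p_i$, with uniformly bounded derivatives, such that
\[
m_0g_0=e^{\varphi}|d\zeta|^2,\qquad\varphi=O(|\zeta|^2),\qquad U^i(p_i)=\partial_{\zeta_1}.
\]
Let $\delta_1=d_{k-1}/L_k$ and $\delta_2=d_k/L_k$, so that $s^{19}\le\delta_i\lesssim s^{17}$. Replace $\varphi$ by $(1-\chi(|\zeta|/\delta_i))\varphi$. The new metric $mg_0$ is Euclidean on the discs $\{|\zeta|<4\delta_i\}$, and
\begin{equation}\label{mbound}
m=1+O(s),\qquad \nabla m/m=s\nabla\sigma+O(s^2).
\end{equation}
We modify the fields in the same way. If $\psi$ is a stream function of $U^1$ or $U^2$ for $m_0g_0$, replace it near each $p_i$ by $\psi-\chi(|\zeta|/\delta_i)(\psi-\psi_{lin})$, where $\psi_{lin}$ is its first order Taylor polynomial in $\zeta$. Let $\tilde U^1,\tilde U^2$ be the fields with these stream functions for $mg_0$. Then $\tilde U^i$ equals $\partial_{\zeta_1}$ on the disc at $p_i$ and vanishes on the other disc. It is bounded in $C^1$, and it differs from $U^i$ only on two discs of radius $O(s^{17})$.

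\subsection{The surface and its modes}

Multiply lengths on sphere $k$ by $L_k$. Replace its Euclidean disc at $p_1$ by the second disc of $\mathcal B_{k-1}$, and its Euclidean disc at $p_2$ by the first disc of $\mathcal B_k$. The radii agree, so this defines a smooth, connected, oriented surface $M$. Its area is at most $C\sum(L_j^2+d_j)<\infty$. A path leaving every compact set must travel a distance at least $\frac14$ along each of infinitely many belts, so $M$ is complete.

Let $E_j\in C^\infty_{c,\sigma}$ be the field equal to $K$ on $\mathcal B_j$ (with $K_{\rho_j}$ in the junctions), to $\tilde U^2$ on sphere $j$, to $\tilde U^1$ on sphere $j+1$, and to zero elsewhere. Let $e_j=E_j/c_j$.

Let $\Sigma_k$ be sphere $k$ with the discs $\{|\zeta|\le2\delta_i\}$ removed. It meets each of $\mathcal B_{k-1}$ and $\mathcal B_k$ in a flat annulus. Let
\[
M_k=\mathcal B_{k-1}\cup\Sigma_k\cup\mathcal B_k,\qquad M_k^*=M_{k-1}\cup M_k\cup M_{k+1},\qquad M_0=\emptyset.
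\]
Only $E_{k-1}$ and $E_k$ are nonzero on $M_k$.

By working \emph{in the units of sphere $k$}, we mean that lengths are divided by $L_k$ and that $s=s_k$. In these units, the two adjacent belts have area $O(s^{14})$. For $\omega\in\R^2$ and $E=\omega_1E_{k-1}+\omega_2E_k$, the construction gives
\begin{align}
\|E-R_\omega\|_{L^\infty(\Sigma_k)}&\lesssim s|\omega|,\label{E1}\\
\left\|DE-\tfrac s6S\nabla\tau_\omega\right\|_{L^2(\Sigma_k)}&\lesssim s^2|\omega|,\label{E2}\\
\|E\|_{L^6(\mathcal B_{k-1}\cup\mathcal B_k)}+\|DE\|_{L^2(\mathcal B_{k-1}\cup\mathcal B_k)}&\lesssim s^2|\omega|.\label{E3}
\end{align}
Since $\int_{S^2}R_\omega\cdot R_{\omega'}=\frac{8\pi}3\omega\cdot\omega'$, in the original units we have
\begin{equation}\label{Gram}
\langle e_i,e_j\rangle=\delta_{ij}+O(s_j),\qquad\langle e_i,e_j\rangle=0\quad\text{if }|i-j|>1.
\end{equation}

\section{Reduction to dyadic dynamics}\label{SecDyn}

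In this section we prove Theorem \ref{Real}. Integrals over $\Sigma_k$ and $S^2$ are taken with respect to $g_0$. Both the viscous term and the nonlinear term will be computed from the following identity.

\begin{lemma}\label{IBP}
Let $T$ be a smooth, symmetric, trace-free tensor on $S^2$ with $\dv_0T=\nabla F$, and suppose that $|T|+|F|\le1$. Then for all $u\in V$, in the units of sphere $k$,
\[
\int_{\Sigma_k}Du:T=-s\int_{\Sigma_k}F\,u\cdot\nabla\sigma+O\big(s^2\|Du\|_{L^2(\Sigma_k)}+s^2\|u\|_{L^6(\Sigma_k)}\big).
\]
\end{lemma}

\begin{proof}
Let $\chi_*$ equal $1-\chi(2|\zeta|/\delta_i)$ near $p_i$ and $1$ elsewhere. It vanishes off $\Sigma_k$, and $\|1-\chi_*\|_{L^2}+\|\nabla\chi_*\|_{L^{6/5}}\lesssim s^2$. Since $T$ is symmetric and trace-free, $Du:T=\nabla u:T$. Up to the stated error, therefore,
\[
\int_{\Sigma_k}Du:T=\int\chi_*\nabla u:T=-\int\chi_*\,u\cdot\nabla F=-\int\chi_*F\,\frac{u\cdot\nabla m}{m}.
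\]
The last step uses $\int mu\cdot\nabla(\chi_*F/m)=0$. Now apply \eqref{mbound}.
\end{proof}

Let $u\in V$. Each circle $\{|\zeta|=3\delta_i\}$ on a sphere bounds a compact part of $M$, so $u$ has no flux through it. It follows that $u$ has the same flux through all cross sections of belt $j$ that avoid the cuts. Define $q_j$ by requiring that $u-q_jE_j$ have zero flux through them, and let
\[
w=u-\sum_{j\ge0}q_jE_j.
\]

\begin{proposition}\label{Rigid}
In the units of sphere $k$,
\[
s\big(|q_{k-1}|+|q_k|\big)+\|Dw\|_{L^2(M_k)}+s^{1/4}\|w\|_{L^6(M_k)}\lesssim\|Du\|_{L^2(M_k)}.
\]
\end{proposition}

\begin{proof}
Let $\omega=(q_{k-1},q_k)$, $\mathcal D=\|Du\|_{L^2(M_k)}$, and $W=\|Dw\|_{L^2(M_k)}$. By \eqref{E2} and \eqref{E3}, $W\lesssim\mathcal D+s|\omega|$.

We first bound $w$ on the belts. Cover $\mathcal B_k$, with bounded overlap, by its junctions and by plain pieces. Apply Lemma \ref{Junction} on each piece, rescale, and sum using $\ell^2\subset\ell^6$. This gives
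\begin{equation}\label{beltbound}
\|w\|_{L^6(\mathcal B_k)}\lesssim\delta_2^{1/3}\|Dw\|_{L^2(\mathcal B_k)},
\end{equation}
and the same bound holds on $\mathcal B_{k-1}$ with $\delta_1$. By H\"older's inequality, the $L^2$ norm of $w$ on the annulus $\{2\delta_i<|\zeta|<4\delta_i\}$ is $O(\delta_iW)$.

Next let $\tilde w=\chi_*w\in H^1(S^2)$. The preceding bound and \eqref{conf} give $\|D_0\tilde w\|_{L^2}\lesssim W+s\|\tilde w\|_{L^2}$. By Korn's inequality on the round sphere, $\tilde w=R_\beta+w'$ for some $\beta\in\R^3$, where $\|w'\|_{H^1}\lesssim\|D_0\tilde w\|_{L^2}$. The average of an $H^1$ function over a disc of radius $\delta$ is at most $C|\log\delta|^{1/2}$ times its norm. Averaging over the two discs on which $\tilde w$ vanishes, we find that
\[
|\beta\times p_i|\lesssim|\log s|^{1/2}\|w'\|_{H^1}+\delta_i|\beta|,\qquad i=1,2.
\]
Since $p_1\perp p_2$, this controls $|\beta|$, and so
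\[
\|\tilde w\|_{H^1}\lesssim|\log s|^{1/2}\big(W+s\|\tilde w\|_{L^2}\big).
\]
Absorbing the last term and using \eqref{beltbound}, we obtain
\begin{equation}\label{wbound}
\|w\|_{L^6(M_k)}\lesssim s^{-1/4}W\lesssim s^{-1/4}\mathcal D+s^{3/4}|\omega|.
\end{equation}

It remains to bound $\omega$. Apply Lemma \ref{IBP} with $T=S\nabla\tau_\omega$ and $F=-2\tau_\omega$, as permitted by Proposition \ref{Comp}. Replace $u$ by $R_\omega$ on the right side, using \eqref{E1} and \eqref{wbound}. This yields
\[
s|\omega|^2\lesssim2s\|\tau_\omega\|_{L^2}^2\lesssim|\omega|\big(\mathcal D+s^{7/4}|\omega|\big).
\]
Hence $s|\omega|\lesssim\mathcal D$, and the other two bounds follow.
\end{proof}

For a sequence $x$, let
\[
\omega_k(x)=\left(\frac{x_{k-1}}{c_{k-1}},\frac{x_k}{c_k}\right)=L_k^{-1}\Gamma_k\hat x_k.
\]

\begin{lemma}\label{Coord}
Let $u\in V$, $\omega=\omega_k(Pu)$, and $\mathcal D=\|Du\|_{L^2(M_k^*)}$. In the units of sphere $k$,
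\begin{align}
s|\omega|+s^{1/4}\big(\|u-R_\omega\|_{L^6(\Sigma_k)}+\|u\|_{L^6(\mathcal B_{k-1})}\big)&\lesssim\mathcal D,\label{C1}\\
|\omega|+\|u-R_\omega\|_{L^2(\Sigma_k)}+\|u\|_{L^2(\mathcal B_{k-1})}&\lesssim\|u\|_{L^2(M_k^*)}.\label{C2}
\end{align}
Furthermore, for $T$ and $F$ as in Lemma \ref{IBP},
\begin{equation}\label{C3}
\int_{\Sigma_k}Du:T=-s\int_{S^2}F\tau_\omega+O(s^{3/4}\mathcal D).
\end{equation}
\end{lemma}

\begin{proof}
The components of $\omega$ are $\langle u,E_j\rangle/c_j^2$ for $j=k-1,k$, and these $E_j$ are supported in $M_k^*$. The Cauchy--Schwarz inequality gives \eqref{C2}. Inserting $u=w+\sum q_iE_i$, and using \eqref{Gram} and Proposition \ref{Rigid}, we find that $\omega=(q_{k-1},q_k)+O(s^{-1/4}\mathcal D)$. Now \eqref{C1} follows from Proposition \ref{Rigid}, \eqref{E1}, and \eqref{E3}. Finally, \eqref{C3} follows from \eqref{C1} and Lemma \ref{IBP}.
\end{proof}

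\begin{proof}[Proof of Theorem \ref{Real}]
\emph{The function spaces.} By \eqref{C1}, in the original units,
\[
\|u\|_{L^6(\Sigma_k\cup\mathcal B_{k-1})}\lesssim L_k^{1/3}s_k^{-1}\|Du\|_{L^2(M_k^*)}=s_0^{-2/3}\|Du\|_{L^2(M_k^*)}.
\]
The sets on the left cover $M$, and those on the right have bounded overlap. Hence $\|u\|_{L^6}\lesssim s_0^{-2/3}\|u\|_V$.

To prove density, note that $\sum s_j^2q_j^2<\infty$, so the series $\sum q_jE_j$ converges in $V$. On the annulus $\Sigma_k\cap\mathcal B_k$, the remainder $w$ has a single-valued stream function $\psi$, which we take to have mean zero. Let $w_k$ equal $w$ on the compact side of this annulus, have stream function $\chi_*\psi$ on the annulus, and vanish beyond it. By \eqref{beltbound} and the rescaled Korn and Poincar\'e inequalities, the $L^2$ norm of $Dw_k$ on the annulus is $O(\|Dw\|_{L^2(\mathcal B_k)})$. Therefore $w_k\to w$ in $V$. Each $w_k$ is a limit of fields in $C^\infty_{c,\sigma}$, by de Rham regularization of the compactly supported closed form $\iota_{w_k}dA$. Proposition \ref{LWP} now gives part 1 of Theorem \ref{Main}.

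\emph{The maps $J$ and $P$.} The bounds between $\ell^2$ and $H$ follow from \eqref{Gram}, as does \eqref{R1} with constant $O(s_0)$. Since $s_k|\omega_k(x)|$ is comparable to $\lambda^k|\hat x_k|$, the bounds between $\cH^1$ and $V$ follow from \eqref{E2}, \eqref{E3}, and \eqref{C1}. We also have $\|e_j\|_{L^{6/5}}\lesssim L_j^{2/3}\le\lambda^{-j}$, which gives \eqref{R4}.

\emph{The viscous term.} Partition $M$ into the sets $\Sigma_k\cup(\mathcal B_{k-1}\setminus\Sigma_{k-1})$, $k\geq1$, where $\Sigma_0=\emptyset$. Let $\omega=\omega_k(x)$, $\omega'=\omega_k(P\phi)$, and $\mathcal D'=\|D\phi\|_{L^2(M_k^*)}$. By \eqref{E2}, \eqref{E3}, and \eqref{C3}, the contribution of the $k$th set to $\fa(Jx,\phi)$ is
\[
\frac s3\int_{\Sigma_k}D\phi:S\nabla\tau_\omega+O(s^2|\omega|\mathcal D')
=\frac23s^2\int_{S^2}\tau_\omega\tau_{\omega'}+O(s^{7/4}|\omega|\mathcal D').
\]
By \eqref{choice1} and $s_k/L_k=\lambda^k$, this equals
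\[
\lambda^{2k}Q_k\big(\hat x_k,\widehat{(P\phi)}_k\big)+O(\theta\lambda^k|\hat x_k|\mathcal D').
\]
Summing over $k$ gives \eqref{R2} with constant $O(s_0^{1/8})$.

\emph{The nonlinear term.} Now let $\omega=\omega_k(Pu)$ and $\mathcal D=\|Du\|_{L^2(M_k^*)}$. Work in the units of sphere $k$, and let
\[
\mathcal G=\big(s^{-1}\mathcal D'\,\|\phi\|_{L^2(M_k^*)}\big)^{1/2}.
\]
Interpolating between \eqref{C1} and \eqref{C2} gives
\[
|\omega'|\lesssim\mathcal G,\qquad\|\phi-R_{\omega'}\|_{L^3(\Sigma_k)}+\|\phi\|_{L^3(\mathcal B_{k-1})}\lesssim s^{3/8}\mathcal G.
\]
By H\"older's inequality with exponents $2,6,3$, the contribution of the $k$th set to $\fb(u,\phi)$ is
\[
2\int_{\Sigma_k}Du:(R_\omega\otimes R_{\omega'})+O(s^{-5/8}\mathcal D^2\mathcal G).
\]
Apply \eqref{C3} with $T$ the symmetric trace-free part of $R_\omega\otimes R_{\omega'}$, and $F=-R_\omega\cdot R_{\omega'}$. By Proposition \ref{Comp}, up to an error of the same size, the contribution is
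\[
2s\int_{S^2}(R_\omega\cdot R_{\omega'})\tau_\omega=\frac{16\pi}{15}\,s\theta\,(v_k\cdot\omega)(\omega_2\omega_1'-\omega_1\omega_2').
\]
To return to the original units, we multiply by $L_k$. Since $s_kL_k^{-2}=\lambda^{5k/2}/s_0$, the choice \eqref{choice2} makes the main term equal to $\theta/s_0$ times the $k$th term of $\fb_0(Pu,P\phi)$. The error is at most
\[
CL_k^{1/2}s_k^{-9/8}\mathcal D^2\|\phi\|_{L^2}^{1/2}\|\phi\|_V^{1/2}
=C\frac{s_k^{3/8}}{s_0}\mathcal D^2\|\phi\|_{L^2}^{1/2}\|\phi\|_V^{1/2}.
\]
Taking $\gamma=s_0/\theta$ and summing gives \eqref{R3} with constant $O(s_0^{1/4})$. The theorem follows on choosing $s_0$ small in terms of $\eta$.
\end{proof}

\section{Finite-time blowup}\label{SecBlow}

\subsection{Blowup for the dyadic system}

Let $\lambda$ be a sufficiently large absolute constant, and set
\[
\kappa=\lambda^{-1},\qquad\Lambda=\lambda^4,\qquad\Theta=\lambda^{1/2},\qquad\eps=e^{-\Lambda\Theta},\qquad\eta_0=\eps^4.
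\]
Write $x_{2n}=\lambda^{-n}a_n$ and $x_{2n+1}=\lambda^{-n}z_n$. With $z_{-1}=0$, our system is
\begin{equation}\label{system}
\begin{aligned}
\partial_ta_n&=\Lambda^n(-z_n^2+\eps z_n)+\Lambda^{n-1}(z_{n-1}-3\kappa a_n),\\
\partial_tz_n&=\Lambda^n\big((a_n-3\kappa)z_n+\eps a_n+\kappa^2a_{n+1}\big).
\end{aligned}
\end{equation}
It is admissible. Indeed, $l_k(\hat x_k)=\lambda^{-5/2}x_k$ for odd $k$, $l_k=0$ for even $k$, and
\begin{multline*}
\fa_0(x,x)=2\kappa^5a_0^2+\sum_{n\ge0}\lambda^{2n}\big(\kappa^5a_n^2-2\eps a_nz_n+\kappa z_n^2\big)\\
+\sum_{n\ge0}\lambda^{2n}\big(2\kappa z_n^2-2\kappa^2z_na_{n+1}+2\kappa^3a_{n+1}^2\big),
\end{multline*}
where each form in parentheses is positive definite. The initial datum $x^0$ has $a_0=\pi$, $z_0=\kappa^3$, and all other entries zero.

\begin{remark}
The leading terms $a'=-z^2$, $z'=az$ move the point $(a,z)$ along a half circle with angular velocity $z$. The next variable $a_{n+1}$ integrates $z_n$, so it rises to about $\pi$, whatever the radius of the circle. The small seed $\eps$ keeps the next stage from starting until this rise is complete.
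\end{remark}

Let $(\mathrm T_n)$ denote the bounds
\[
|a_{n+1}|\le\kappa^2,\qquad|z_{n+1+i}|\le\eps\kappa^{i+1},\qquad|a_{n+2+i}|\le\eps\kappa^i\qquad\text{for all }i\ge0.
\]
We say that $x$ is \emph{ready at stage $n$} if $(\mathrm T_n)$ holds and
\[
3\le a_n\le4,\qquad z_n=\kappa^3,\qquad|a_m|,|z_m|\le6-2^{m+1-n}\quad\text{for }m<n.
\]
The datum $x^0$ is ready at stage $0$.

\begin{lemma}\label{Step}
Suppose that $x$ is as in Theorem \ref{Dyadic}, and that $x(t_n)$ is ready at stage $n$. Then one of the following holds.
\begin{enumerate}
\item There is a time $t_{n+1}<T$, with $\Theta/8\le\Lambda^n(t_{n+1}-t_n)\le\Theta$, at which $x$ is ready at stage $n+1$.
\item We have $T\le t_n+\Theta\Lambda^{-n}$.
\end{enumerate}
Moreover, $\lambda^n\le X\le7\lambda^{n+1}$ on $[t_n,t_{n+1}]$ in the first case, and on $[t_n,T)$ in the second.
\end{lemma}

\begin{proof}
Implicit constants in this proof are absolute. We use the time $\tau=\Lambda^n(t-t_n)$. Consider the largest interval, starting at $0$ and contained in both $[0,\Theta]$ and the interval of existence, on which
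\begin{equation}\label{boot}
|a_m|,|z_m|\le7\quad(m\le n+1),\qquad|z_{n+1}|\le\kappa^3,\qquad(\mathrm T_{n+1}).
\end{equation}
All estimates below are made on this interval. The inequalities \eqref{boot} are strict at $\tau=0$. Since $x$ is continuous in $\cH^1$, we have $\lambda^m(|a_m|+|z_m|)\to0$ locally uniformly in time. Hence, if the interval ends before $\Theta$ and before the solution ends, one of the inequalities is an equality at its endpoint.

The bounds \eqref{boot} give $X\le7\lambda^{n+1}$. The forcing $G$ therefore contributes at most $\eps^3\Lambda^m\kappa^{2(m-n)}$ to $\partial_ta_m$ and to $\partial_tz_m$. Writing
\[
(a,z,b,w,c)=(a_n,z_n,a_{n+1},z_{n+1},a_{n+2}),
\]
we have
\begin{align*}
a'&=-z^2+O(\kappa^4),\\
z'&=(a-3\kappa)z+\kappa^2b+O(\eps),\\
b'&=z-3\kappa b-\Lambda w^2+O(\Lambda\eps),\\
\Lambda^{-1}w'&=(b-3\kappa)w+\eps b+\kappa^2c+O(\eps^2),\\
\Lambda^{-1}c'&=w-3\kappa c+O(\Lambda\eps^2).
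\end{align*}

\emph{Step 1: the later stages.} If $|c|=\kappa^2$, then $\Lambda^{-1}|c|'\le-2\kappa^3+O(\Lambda\eps^2)<0$. Now let $m=n+2+i$, and note that $|a_m|\le\kappa^{i+2}$. If $|z_m|=\eps\kappa^{i+1}$, then
\[
\Lambda^{-m}\partial_t|z_m|\le-(3\kappa-\kappa^2)\eps\kappa^{i+1}+2\eps\kappa^{i+2}+\eps^3\kappa^{2i}<0.
\]
If $|a_{m+1}|=\eps\kappa^i$, then
\[
\Lambda^{-m}\partial_t|a_{m+1}|\le-2\eps\kappa^{i+1}+O(\Lambda\eps^2\kappa^i)<0.
\]
Thus equality is never reached in $(\mathrm T_{n+1})$.

\emph{Step 2: the earlier stages.} For $m<n$ we have $|a_m'|+|z_m'|\lesssim\lambda^{2(m-n)}$. Over a time at most $\Theta$, each variable changes by at most $2^{m-n}$. Hence $|a_m|,|z_m|\le6-2^{m-n}$.

\emph{Step 3: the pulse.} Write $(a,z)=R(\cos\alpha,\sin\alpha)$, with $\alpha$ continuous and $\alpha(0)=O(\kappa^3)$. Since $(R^2)'=O(\kappa)$ and $\kappa\Theta=\kappa^{1/2}$, we have $2.9\le R\le4.1$. In particular, $X\ge\lambda^n$. Furthermore,
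\[
\alpha'=z+O(\kappa)=R\sin\alpha+O(\kappa),
\]
so $|\alpha|\le\pi+O(\kappa)$. Since $\Lambda w^2\le\kappa^2$, we also have $b'=z+O(\kappa)$. Therefore
\begin{equation}\label{area}
b=\alpha+O(\kappa^{1/2}),\qquad|b|\le3.5.
\end{equation}
The only equality that can occur in \eqref{boot} is now $|w|=\kappa^3$.

\emph{Step 4: the delay.} The function $Y=|w|+\kappa|c|+\eps$ satisfies $Y(0)\le2\eps$, and $Y'\le4\Lambda Y$ almost everywhere. Hence
\begin{equation}\label{delay}
|w|\le2\eps^{1/2}<\kappa^3\qquad\text{for }\tau\le\Theta/8.
\end{equation}

\emph{Step 5: the rise of $b$.} Let $\tau\le\Theta/8$. As long as $a\ge1$ and $z\ge\kappa^3/2$, the bound \eqref{delay} gives $b'>-3\kappa b$. Thus $b\ge-\kappa^2$, and consequently $z'\ge z/2$. It follows that $z\ge\kappa^3e^{\tau/2}$ until $a$ reaches $1$. Unless the interval ends first, this happens at a time $\tau_1=O(\log\lambda)$, and then $1<\alpha(\tau_1)<\pi/2$.

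On $1\le\alpha\le3.1$, the derivative $\alpha'$ is bounded below by a positive constant. Hence $\alpha>1$ for $\tau\ge\tau_1$, and $\alpha\ge3.1$ for $\tau\ge\tau_1+O(1)$. By \eqref{area},
\begin{equation}\label{blower}
b\ge-\kappa^2\quad\text{for all }\tau,\qquad 3\le b\le4\quad\text{for }\tau\ge\Theta/8.
\end{equation}

\emph{Step 6: the start of the next pulse.} We claim that $w\ge-\eps/2$ and $c\ge-\eps/(4\kappa)$. Both inequalities are strict initially. If $c$ reaches its bound first, then at that time
\[
\Lambda^{-1}c'\ge\frac\eps4-O(\Lambda\eps^2)>0.
\]
If $w$ reaches its bound first, then by \eqref{blower},
\[
\Lambda^{-1}w'\ge-\frac{\kappa^2\eps}2+\frac{3\kappa\eps}2-\frac{\kappa\eps}4-O(\eps^2)>0.
\]
Both cases are impossible, which proves the claim. For $\tau\ge\Theta/8$ we now have
\[
\Lambda^{-1}(w+\eps)'=(b-3\kappa)(w+\eps)+3\kappa\eps+\kappa^2c+O(\eps^2)\ge2(w+\eps).
\]
If the interval reached $\tau=\Theta$, this would give $w+\eps\ge\frac12\eps^{-3/4}$, contrary to \eqref{boot}.

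Therefore either the solution ends while \eqref{boot} holds, which is the second alternative, or $w=\kappa^3$ at some time in $[\Theta/8,\Theta]$. At that time $x$ is ready at stage $n+1$, by Steps 1--3 and \eqref{blower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dyadic}]
Iterate Lemma \ref{Step} from $t_0=0$. If the iteration never stops, then $X(t_n)\to\infty$, and the continuity of $X$ forces $T=\lim t_n$. In either case, $[0,T)$ is a union of consecutive intervals $I_n$ with
\[
|I_n|\le\Theta\Lambda^{-n},\qquad\lambda^n\le X\le7\lambda^{n+1}\quad\text{on }I_n.
\]
Hence $T\le2\Theta$ and $X\ge1$. From here on, constants may depend on $\lambda$. For $t\in I_n$,
\[
\int_0^t(t-\tau)^{-3/4}X(\tau)^2\,d\tau\le C\sum_{m\le n}\lambda^{2m}|I_m|^{1/4}\le C\lambda^n\le CX(t).
\]
If $X$ is unbounded, then the iteration never stops, and $|I_n|\ge\Theta\Lambda^{-n}/8$ for all $n$. Thus $T-t$ is comparable to $\lambda^{-4n}$ on $I_n$.
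\end{proof}

\subsection{Blowup for the Navier--Stokes equation}

Apply Theorem \ref{Real} to the system \eqref{system}, with $0<\eta\le1$ to be chosen. Until $\eta$ is fixed, all constants are independent of it. We extend $J$ to functionals by $\langle Jf,\phi\rangle=\langle f,P\phi\rangle$.

\begin{lemma}\label{Semi}
For all $t>0$,
\[
\|e^{-tA}Jf-Je^{-tA_0}f\|_V\le C\eta\min\big(\|f\|_{\cH^1},\,t^{-3/4}\|f\|_*\big).
\]
\end{lemma}

\begin{proof}
Complexify the spaces. For $\mu\ne0$ with $|\arg\mu|\le3\pi/4$, let
\[
y=(\mu+A_0)^{-1}f,\qquad v=(\mu+A)^{-1}Jf-Jy.
\]
The spectral theorem gives $\|y\|_{\cH^1}\le C|\mu|^{-1}\|f\|_{\cH^1}$. Testing the equation for $y$ against $y$ gives
\[
|\mu|\|y\|_{\ell^2}^2+\|y\|_{\cH^1}^2\le C\|f\|_*\|y\|_{\ell^2}^{1/2}\|y\|_{\cH^1}^{1/2},
\]
and hence $\|y\|_{\cH^1}\le C|\mu|^{-1/4}\|f\|_*$. Since $P$ is the adjoint of $J$,
\[
\mu\langle v,\phi\rangle+\fa(v,\phi)=\fa_0(y,P\phi)-\fa(Jy,\phi).
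\]
Testing against $v$ and using \eqref{R2}, we obtain $\|v\|_V\le C\eta\|y\|_{\cH^1}$. Now integrate $e^{\mu t}v/(2\pi i)$ over the contour formed by the arc $|\mu|=1/t$, $|\arg\mu|\le3\pi/4$, and the two rays leaving its endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Part 1 is contained in Theorem \ref{Real}. For part 2, write the velocity as $\gamma u$, so that $\partial_tu+Au+\gamma B(u)=0$. Suppose that
\[
\|u^0-Jx^0\|_V<\eta.
\]
This defines an open set of velocities containing $\gamma Jx^0\in C^\infty_{c,\sigma}$. On $[0,T_{max})$, let $y=Pu$, and define
\begin{align*}
x(t)&=e^{-tA_0}x^0-\int_0^te^{-(t-\tau)A_0}B_0(y(\tau))\,d\tau,\\
\mathcal I(t)&=1+\int_0^t(t-\tau)^{-3/4}\|u(\tau)\|_V^2\,d\tau.
\end{align*}
The estimate \eqref{smooth} also holds for $A_0$. By Proposition \ref{B0}, $x$ is therefore continuous in $\cH^1$, with
\begin{equation}\label{F0}
\|x(t)\|_{\cH^1}\le C+C\int_0^t(t-\tau)^{-3/4}|y(\tau)|_\infty^2\,d\tau\le C\mathcal I(t).
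\end{equation}
Its components are $C^1$, and it solves the equation in \eqref{pert} with $G=B_0(x)-B_0(y)$.

Subtract the Duhamel formulas for $u$ and $Jx$. By \eqref{R3}, \eqref{smooth}, and Lemma \ref{Semi}, we have $\|u-Jx\|_V\le C\eta\,\mathcal I$. Combining this with \eqref{R1} and \eqref{F0}, we find a constant $C_2\ge1$ such that
\begin{align}
|y-x|_\infty&\le C_2\eta\,\mathcal I,\label{F1}\\
\|u(t)\|_V&\le C_2\left(1+\int_0^t(t-\tau)^{-3/4}|y(\tau)|_\infty^2\,d\tau\right)+C_2\eta\,\mathcal I(t).\label{F2}
\end{align}

Let $X=|x|_\infty$. By Proposition \ref{B0}, there is $0<\eta_1<1$ such that $|y-x|_\infty\le\eta_1X$ implies the bound on $G$ in \eqref{pert}. Let $C_3=4C_2(1+4C_1)$, and fix $\eta$ so that
\[
C_2\eta\,(1+C_1C_3^2)\le\eta_1/2.
\]
This fixes the surface. We claim that on all of $[0,T_{max})$,
\begin{equation}\label{F3}
|y-x|_\infty\le\eta_1X,\qquad\|u\|_V\le C_3X.
\end{equation}
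Both inequalities are strict at $t=0$. On any initial interval where they hold, Theorem \ref{Dyadic} applies to $x$. There we have $|y|_\infty\le2X$, and \eqref{Xbounds} gives $X\geq 1$ and $\mathcal I\le(1+C_1C_3^2)X$. Hence \eqref{F1} and \eqref{F2} give
\[
|y-x|_\infty\le\tfrac12\eta_1X,\qquad\|u\|_V\le\big(C_2(1+4C_1)+\tfrac12\big)X\le\tfrac12C_3X.
\]
The claim follows by continuity.

Theorem \ref{Dyadic} therefore applies with $T=T_{max}$, and so $T_{max}\le C_1$. By Proposition \ref{LWP}, $\|u\|_V$ is unbounded. By \eqref{F3}, $X$ is unbounded as well, and is thus comparable to $(T_{max}-t)^{-1/4}$. Finally, \eqref{F3}, \eqref{R4}, and the embedding $V\hookrightarrow L^6$ give
\[
(1-\eta_1)X\le|Pu|_\infty\le C_0\|u\|_{L^6}\le C_M\|u\|_V\le C_MC_3X,
\]
where $C_M$ depends on the surface. This gives the stated rates.
\end{proof}

\appendix

\section{Mode interaction computations}\label{App}

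\begin{proposition}\label{Comp}
With the notation \eqref{sphdefs}, the following hold on the round unit sphere.
\begin{enumerate}
\item We have $\Delta\tau_\omega=-6\tau_\omega$ and $\dv_0S\nabla\tau_\omega=-2\nabla\tau_\omega$.
\item If $T$ is the symmetric trace-free part of $R_\omega\otimes R_{\omega'}$, then $\dv_0T=-\nabla(R_\omega\cdot R_{\omega'})$.
\item Every positive definite form on $\R^2$ equals $\frac23\int\tau_\omega\tau_{\omega'}$ for some $N$ with $N\mathbf e_3=0$.
\item If $N=N^0+v\otimes\mathbf e_3+\mathbf e_3\otimes v$, where $N^0\mathbf e_3=0$ and $v\in\R^2$, then for all $\omega,\omega'\in\R^2$,
\[
\int_{S^2}(R_\omega\cdot R_{\omega'})\tau_\omega=\frac{8\pi}{15}(v\cdot\omega)(\omega_2\omega_1'-\omega_1\omega_2').
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega\xi=\omega\times\xi$. Then $\tau_\omega=\xi\cdot[N,\Omega]\xi$. The commutator is symmetric and trace-free, so $\tau_\omega$ is a spherical harmonic of degree two. On the unit sphere $\dv_0\nabla^2f=\nabla\Delta f+\nabla f$, and hence $\dv_0S\nabla f=\frac12\nabla\Delta f+\nabla f$. This proves part 1.

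Killing fields $R,R'$ are divergence free and satisfy $\nabla_RR'+\nabla_{R'}R=-\nabla(R\cdot R')$. The symmetric part of $R\otimes R'$ thus has divergence $-\frac12\nabla(R\cdot R')$. Subtracting $\frac12(R\cdot R')I$ gives part 2.

For the remaining parts we use the identity
\[
\int_{S^2}(\xi\cdot F\xi)(\xi\cdot F'\xi)=\frac{8\pi}{15}F:F',
\]
valid when $F$ is symmetric and trace-free. If $N=\diag(n_1,n_2,0)$ and $\omega\in\R^2$, it gives
\[
\frac23\int_{S^2}\tau_\omega^2=\frac{16\pi}{45}\big|[N,\Omega]\big|^2=\frac{32\pi}{45}\big(n_2^2\omega_1^2+n_1^2\omega_2^2\big).
\]
Rotating about $\mathbf e_3$ gives part 3.

Finally, $R_\omega\cdot R_{\omega'}=\omega\cdot\omega'-(\omega\cdot\xi)(\omega'\cdot\xi)$ and $[N,\Omega]\omega=-\omega\times N\omega$. Therefore
\[
\int_{S^2}(R_\omega\cdot R_{\omega'})\tau_\omega=\frac{8\pi}{15}(\omega\times N\omega)\cdot\omega'.
\]
In part 4 we have $N\omega=N^0\omega+(v\cdot\omega)\mathbf e_3$. The vector $\omega\times N^0\omega$ is vertical, so it does not contribute, and $\omega\times\mathbf e_3=(\omega_2,-\omega_1,0)$.
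\end{proof}

\end{document}
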